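# Prandtl's expansion in an infinite nozzle holds exactly when the boundary layers do not separate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gao and Xin justified Prandtl's expansion for steady plane Navier–Stokes flow into the vertex of an infinite nozzle. They assumed that the wall curvature decreases or, more generally, that the pressure gradient is everywhere strictly favourable. We remove these assumptions. In every smooth nozzle with asymptotically conical ends, the expansion holds if and only if neither Prandtl layer separates. The pressure gradient may be adverse on arbitrarily long intervals, and the profiles may have inflection points. We also prove an explicit criterion of Thwaites type for non-separation.

## 1. Introduction

### 1.1 Known results

Consider steady incompressible plane flow with viscosity $\nu$ and no-slip walls. The flow comes from infinity and leaves through the vertex of a nozzle with flux $Q$.

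Gao and Xin [GX] constructed such flows for small $\nu/Q$. They showed that these flows are approximated by the potential flow plus two Prandtl layers, with relative error $O(\sqrt{\nu/Q})$. Their theorem concerns symmetric nozzles with decreasing wall curvature. They note that the proof extends to asymmetric nozzles, and to walls along which the potential flow strictly accelerates. This acceleration, and the resulting concavity of the Prandtl profile, give the positivity in their stability estimate.

The other results for a fixed impermeable wall have similar restrictions.

- Guo–Iyer [GI1] and Gao–Zhang [GZ1, GZ2] treat short plates. The recent axisymmetric theorem [GLMZ] also needs a short domain.
- Long plates are covered for concave profiles under a shear or nearly shear outer flow [GZ1], and near the Blasius profile by Iyer–Masmoudi [IM].
- Forced periodic shear layers are covered for small periods [GM], or under a spectral condition [CWZ].

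The recent global result [MWWWW] needs no structural assumption on the profile, but it uses strong suction. Under an adverse pressure gradient, Prandtl layers can separate [DM, SWZ].

To our knowledge, the expansion has not previously been justified for general non-concave layers without a restriction on the length. We do this in the setting of [GX].

### 1.2 Setting

Let $S=\mathbb R\times(0,1)\subset\mathbb C$, $d=\min(y,1-y)$ and $m(z)=\min(z,1)$. We write $C_b^\infty$ for smooth functions that are bounded together with all their derivatives.

A **nozzle** is the image of $S$ under an injective holomorphic map $F$ such that the harmonic function $h=-\log|F'|$ satisfies
$$\nabla h\in C_b^\infty(\bar S),\qquad \nabla h\to(\alpha_\pm,0)\ \text{ uniformly as }x\to\pm\infty,\qquad \alpha_\pm>0. \tag{1.1}$$
Here $\alpha_-$ is the opening angle at infinity and $\alpha_+$ is the angle at the vertex. Lemma 6.1 shows that every smooth channel with asymptotically conical ends is a nozzle, including those of [GX].

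Put $\delta=\sqrt{\nu/Q}$ and $b=(b_1,b_2)=2\nabla h$. Write the stream function as $Q\Psi\circ F^{-1}$, and set $(U,V)=\nabla^\perp\Psi=(\Psi_y,-\Psi_x)$. The vorticity equation, the no-slip condition and the flux condition become
$$\begin{gathered}\mathcal N(\Psi):=\nabla^\perp\Psi\cdot(\nabla+b)\Delta\Psi-\delta^2(\Delta+2b\cdot\nabla+|b|^2)\Delta\Psi=0,\\ \Psi=y,\quad \Psi_y=0\quad\text{on }\partial S.\end{gathered}\tag{1.2}$$
This is the problem of [GX], whose variables are $\xi=-2x$ and $\psi=1-2y$. The potential flow is $\Psi=y$, and its speed is $Qe^h$.

Call $a\in C_b^\infty(\mathbb R)$ a **wall function** if it has limits $\alpha_\pm>0$ at $\pm\infty$. The wall $y=i$, where $i=0,1$, has the wall function $a_i=h_x(\cdot,i)$. The pressure gradient is adverse where $a_i<0$. With $Y=d/\delta$, Prandtl's equations are
$$uu_x+vu_Y-u_{YY}=a(1-u^2),\quad u_x+v_Y=0,\quad u|_{Y=0}=v|_{Y=0}=0,\quad u|_{Y=\infty}=1.\tag{1.3}$$
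In the von Mises variables $z=\int_0^Yu$ and $w=u^2$, they read
$$\mathcal V(w):=w_x-\sqrt w\,w_{zz}-2a(1-w)=0.\tag{1.4}$$

An **attached layer** on $(-\infty,X)$ is a smooth solution of (1.4) in $(-\infty,X)\times(0,\infty)$ such that, for each $X'<X$, the ratio $w/m(z)$ lies between two positive constants on $\{x\le X'\}$.

**Proposition 1.1.** For every wall function $a$ there is a largest $x_*(a)\in(-\infty,\infty]$ such that an attached layer exists on $(-\infty,x_*)$. This layer is unique, and it gives a solution of (1.3) that is smooth up to $Y=0$. If $x_*<\infty$, then
$$\liminf_{x\uparrow x_*}u_Y(x,0)=0.$$

We say that the wall **separates** if $x_*<\infty$. By the proposition, this is the classical notion of vanishing wall shear.

### 1.3 New results

**Theorem A.** For any nozzle, the following are equivalent.

(a) Neither wall separates.

(b) There are $c,C,\gamma>0$ such that, for a sequence $\delta\to0$, problem (1.2) has smooth solutions with
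$$U\ge c\,m(d/\delta),\qquad |U-1|\le C(\delta+e^{-\gamma d/\delta}),\qquad |U_x|+\delta|U_y|\le C.\tag{1.5}$$

Suppose (a) holds, and let $u_0,u_1$ be the two Prandtl layers. Then for every $0<\delta\le\delta_0$, problem (1.2) has a solution $\Psi\in C_b^\infty(\bar S)$ that satisfies (1.5) and the following. All constants depend only on the nozzle.

1. Uniformly in $S$,
$$\big|U-[u_0(x,y/\delta)+u_1(x,(1-y)/\delta)-1]\big|+|V|\le C\delta .$$
The expansion holds to every order: the approximations $\Psi^N$ of Section 3 satisfy $\|\Psi-\Psi^N\|_{C^k}=O(\delta^{N+1-k})$ for each fixed $N$ and $k$.
2. No other solution $\Psi'\in C_b^\infty(\bar S)$ satisfies $\|\nabla(\Psi'-\Psi)\|_\infty\le c\delta$.
3. As $x\to\pm\infty$, $(U,V)\to(U_\pm(y),0)$ uniformly. Here $U_\pm$ is the unique nonnegative Jeffery–Hamel profile with unit flux in the wedge of angle $\alpha_\pm$.

The first estimate in 1, together with 3, is the conclusion of [GX, Theorem 1.1]. The next theorem describes the range of hypothesis (a). Define
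$$T(x)=a(x)I(x),\qquad I(x)=\int_{-\infty}^x\exp\Big(-4\int_{x'}^xa\Big)dx'.$$
In terms of the inviscid wall speed $U_e$ and the downstream arc length $s$, one has $T=U_e'U_e^{-6}\int_{-\infty}^sU_e^5$. Up to a constant factor, this is the parameter in Thwaites' empirical separation rule [Th].

**Theorem B.**

1. If $T\ge-1/48$ everywhere, the wall does not separate. In particular, $a\ge0$ suffices.
2. There are nozzles satisfying (a) in which $U_e$ decreases by an arbitrarily large factor along an interval. Throughout that interval the Prandtl profile has an inflection point.
3. There are nozzles whose walls separate, so that (b) fails.
4. Let $a$ be a wall function with $\|a\|_\infty<\pi$, and let $X<x_*(a)$. Then some nozzle satisfying (a) has layers that coincide with the layer of $a$ for $x\le X$.

The condition $\|a\|_\infty<\pi$ can always be arranged by scaling. Thus Navier–Stokes flows realize Prandtl layers arbitrarily close to their separation points. We do not claim that $1/48$ is sharp, and we do not describe flows that separate.

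### 1.4 Method and conventions

We test the linearized equation for a perturbation $\phi$ against the quotient $\phi/U$, following [GI1, GZ1, GX]. A steeply decreasing weight in $x$ controls the terms that have the wrong sign for non-concave profiles. On a long domain, such a weight creates a large error term.

The new observation is that this error involves only $\phi$ itself, without derivatives, on a bounded set. It is therefore compact, uniformly in $\delta$. We remove it by a uniqueness argument for the linearized *Euler* equation, in which the boundary layer no longer appears.

Throughout, $\mu=\frac12\min\alpha_\pm$. "Interior estimates" means the Krylov–Safonov and Schauder estimates on backward parabolic cylinders [Li]. By interpolation, a $C_b^\infty$ function that tends to zero, or decays exponentially, does so with all its derivatives.

## 2. The Prandtl layer

We use barriers in the manner of Oleinik [OS]. For earlier regularity theory see [GI2, WZ]. We give full proofs because we need bounds on the whole line, with no sign condition on $a$.

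For constant $a=\alpha>0$, problem (1.3) has the classical sink solution
$$\bar u_\alpha=3\tanh^2\!\big(\sqrt{\alpha/2}\,Y+\operatorname{artanh}\sqrt{2/3}\big)-2,\qquad \bar u_\alpha''=-\alpha(1-\bar u_\alpha^2).$$
Its von Mises form $W_\alpha(z)=W_1(\sqrt\alpha z)$ is concave. Since $W_1'/(1-W_1)=2\sqrt{2(2+\bar u_1)/3}\,/(1+\bar u_1)$, we have
$$1-e^{-z}\le W_1(z)\le1-e^{-3z}.\tag{2.1}$$

### 2.1 Comparison

Let $\mathcal M=\partial_x-A\partial_z^2+H$, with $A>0$, on $(-\infty,X]\times(0,z_0)$, where $z_0\le\infty$. We use the following principle.

> Let $B>0$ and $\mathcal MB>0$. Suppose $\mathcal Mq\le0$ wherever $q>0$. Suppose also that $q_+/B\to0$ uniformly as $x\to-\infty$, as $z\to0$, and as $z\to z_0$. Then $q\le0$.

Indeed, at a positive maximum $\kappa$ of $q/B$ we would have $\mathcal M(q-\kappa B)\ge0$, a contradiction.

Call $\mathcal M$ *admissible* if $z_0=\infty$ and, for some $K$ and $R$,
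$$H\ge\mu-K1_{\{|x|\le R\}}-\frac{A}{8z^2}1_{\{z<1\}}.$$
Let $\Theta(x)\ge1$ be smooth, bounded and nondecreasing, with $\Theta'\ge K\Theta$ on $[-R,R]$. Then
$$\mathcal M(\Theta\sqrt z)\ge\Theta\sqrt z\,\Big(\mu+\frac A{8z^2}\Big).\tag{2.2}$$

**Lemma 2.1.**

(i) Let $\mathcal M$ be admissible. If $q\le Cm(z)$ and $\mathcal Mq\le0$ wherever $q>0$, then $q\le0$.

(ii) Let $\frac12<\kappa<1$ and $A\ge c\sqrt z$. Suppose that, for $z\le1$, the function $q/\sqrt z$ is bounded and
$$|q_x-Aq_{zz}|\le\eta(z)z^{-3/2}|q|+C_1z^{\kappa-3/2},\qquad \eta(0+)=0.$$
Then $|q|\le C\big(C_1+\sup|q(\cdot,z_0)|\big)z^\kappa$ for $z\le z_0$. Here $z_0$ and $C$ depend only on $c,\kappa,\eta$.

*Proof.* For (i), take $B=e^{-\mu x/2}\Theta\sqrt z$.

For (ii), take $H=-\eta z^{-3/2}$ and $B=e^{-x}z^{1/4}$. For small $z$ we have $\mathcal MB>0$ and $\mathcal Mz^\kappa\ge c'z^{\kappa-3/2}$. Apply the principle to $\pm q-C'z^\kappa$. ∎

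For positive $w$ and $\tilde w$ we have $\mathcal V(w)-\mathcal V(\tilde w)=\mathcal M[w,\tilde w](w-\tilde w)$, where
$$\mathcal M[w,\tilde w]=\partial_x-\sqrt{\tilde w}\,\partial_z^2+2a-\frac{w_{zz}}{\sqrt w+\sqrt{\tilde w}}.$$
This operator is admissible if $w$ is concave in $z$. So Lemma 2.1(i) allows comparison with concave subsolutions and supersolutions.

### 2.2 Uniform regularity

Let $w$ be an attached layer on $(-\infty,X)$. Put $J=\mathbb R$ if $X=\infty$. Otherwise put $J=(-\infty,X']$ for any $X'<X$. Let $\mathcal E$ be the class of functions in $C_b^\infty(J\times[0,\infty))$ that are $O(e^{-\gamma Y})$ for some $\gamma>0$.

**Proposition 2.2.** The attached layer is unique. It defines a solution of (1.3) with
$$u-1\in\mathcal E,\qquad u\ge c\,m(Y),\qquad u_Y\ge0\qquad (x\in J).$$
As $x\to\pm\infty$ within $J$, $(u,v)\to(\bar u_{\alpha_\pm},0)$ uniformly, with all derivatives.

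*Proof.* **Step 1: bounds.** For $\alpha\ge\sup a$ we have $\mathcal V(W_\alpha)\ge0$, so $w\le W_\alpha<1$.

Fix $R$ with $a\ge\mu$ for $|x|\ge R$. In that region $\mathcal V(\epsilon W_\mu)\le0$ for $0<\epsilon\le1$. If $X=\infty$, choose $\epsilon$ so that $\epsilon W_\mu\le w$ for $x\le R$. Comparison extends this inequality to all $x$. So in all cases $c_1m\le w\le Cm$ on $J$.

The admissible operator $\partial_x-\sqrt w\,\partial_z^2+2a$ annihilates $1-w$, and $\Theta e^{-\sqrt\mu z}$ is a supersolution. Hence $1-w\le Ce^{-\sqrt\mu z}$. By interior estimates, all derivatives of $w$ decay exponentially for $z\ge1$.

**Step 2: blow-up at the wall.** The function $r^{-1}w(x_0+r^{3/2}x,rz)$ solves (1.4) with $a(1-w)$ replaced by $r^{1/2}a(1-rw)$. Interior estimates give
$$|\partial_x^k\partial_z^lw|\le C_{kl}\,z^{1-3k/2-l}\qquad(z\le1).\tag{2.3}$$
We claim that
$$zw_{zz}\to0\quad\text{as }z\to0,\text{ uniformly on }J.\tag{2.4}$$
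Any limit $w_\infty$ of these rescalings, with $r\to0$ and varying $x_0$, satisfies
$$\partial_xw_\infty=\sqrt{w_\infty}\,\partial_z^2w_\infty,\qquad c_1z\le w_\infty\le Cz\qquad(x\le0,\ z>0).$$
It suffices to show that $w_\infty/z$ is constant. We use Krylov's boundary oscillation argument.

Let $\mathcal C_r=(-r^{3/2},0]\times(0,r)$. Let $\ell$ and $\ell+D$ be the infimum and supremum of $w_\infty/z$ on $\mathcal C_4$. One of the nonnegative functions $w_\infty-\ell z$ and $(\ell+D)z-w_\infty$, call it $f$, has $f(-2,1)\ge D/2$. It solves $f_x=\sqrt{w_\infty}f_{zz}$.

Put $\gamma=\frac34\sqrt{c_1}$, and fix $z_1<\frac12$ with $z_1+z_1^{3/2}\le\gamma/2$. Harnack's inequality gives $f\ge2\vartheta D$ on $[-1,0]\times[z_1,1]$, with $\vartheta=\vartheta(c_1,C)>0$. For $x_0\in[-\frac12,0]$, the function
$$\vartheta D\,\big(z+z^{3/2}-\gamma(x_0-x)\big)$$
is a subsolution. It lies below $f$ on the parabolic boundary of $[x_0-\frac12,x_0]\times[0,z_1]$. Hence $f\ge\vartheta Dz$ on $\mathcal C_{1/2}$.

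By scaling, the oscillation of $w_\infty/z$ on $\mathcal C_{r/8}$ is at most $1-\vartheta$ times its oscillation on $\mathcal C_r$, for every $r$. These oscillations are bounded, so they vanish. This proves (2.4).

**Step 3: the ends.** Any limit of translates $w(\cdot+x_n,\cdot)$ with $x_n\to\pm\infty$ solves (1.4) with $a\equiv\alpha_\pm$ and is comparable to $m$. By comparison it equals $W_{\alpha_\pm}$. Hence $w\to W_{\alpha_\pm}$ with all derivatives, uniformly on each set $\{z\ge z_0\}$ with $z_0>0$.

**Step 4: uniqueness and monotonicity.** If $\tilde w\ge cm$, then $\mathcal M[w,\tilde w]$ is admissible. For small $z$ this follows from (2.4). For the remaining $z$ it follows from Step 3 and the concavity of $W_{\alpha_\pm}$.

Lemma 2.1(i) now gives uniqueness. With $\tilde w(x,z)=w(x,z+s)$ and $s>0$, it also gives $w\le\tilde w$. Thus $w_z\ge0$.

**Step 5: derivatives in $x$.** For $z\le1$, write $O(z^{s-})$ for a quantity that is $O(z^{s-\epsilon})$ for every $\epsilon>0$. We show by induction that $w_k:=\partial_x^kw=O(z^{1-})$.

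Let $\tilde w=w(x-s,z)$, and let $q$ be the backward difference quotient of $w_k$ with step $s$. For $k=0$ we have $\mathcal M[w,\tilde w]q=O(1)$. So (2.4) and Lemma 2.1(ii) give $q=O(z^{1-})$, uniformly in $s$.

Now let $k\ge1$, and assume the claim up to order $k$. Differentiating $w_{zz}=w^{-1/2}(w_1-2a(1-w))$ $k$ times gives
$$\partial_xw_k-\sqrt w\,\partial_z^2w_k=\Pi_k,\tag{2.5}$$
where $\Pi_k$ is a polynomial in $w,\ w_1/w,\dots,w_k/w$ and $a,\dots,a^{(k)}$. Interpolating on $[z,2z]$ between $w_k=O(z^{1-})$ and (2.3) with large $l$ gives $\partial_z^2w_k=O(z^{-1-})$. The difference quotient of (2.5) therefore yields
$$|q_x-\sqrt{\tilde w}\,q_{zz}|\le O(z^{-1-})|q|+O(z^{-1/2-}),$$
uniformly in $s$. Lemma 2.1(ii) gives $w_{k+1}=O(z^{1-})$, which completes the induction.

By (2.5), $\partial_z^2w_k=O(z^{-1/2-})$, which is integrable. Hence $w_k=O(z)$ for all $k$.

**Step 6: normal derivatives.** Put $t=\sqrt z\le1$ and $\hat w=w/z$. Integrating $(zw_z-w)_z=zw_{zz}$ gives
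$$\hat w_t=4\int_0^1s^2g(x,st)\,ds,\qquad g:=tw_{zz}=\hat w^{-1/2}\big(t^2\hat w_x-2a(1-t^2\hat w)\big).\tag{2.6}$$
Suppose $\partial_x^j\partial_t^l\hat w$ is bounded for all $j$ and all $l\le n$. Then (2.6) gives the same for $l=n+1$. Step 5 is the case $n=0$. So $\hat w$ is $C_b^\infty$ in $(x,t)$.

Near the wall, $u=t\sqrt{\hat w}$ and $Y=2\int_0^t\hat w^{-1/2}dt'$. For $z\ge1$, the function $Y-z$ is $C_b^\infty$ by Step 1. The assertions about $u$ and $v=-\int_0^Yu_x$ follow. ∎

### 2.3 The linearized Prandtl equation

**Lemma 2.3.** Let the layer be attached on $\mathbb R$, and let $f\in\mathcal E$. Then
$$\mathcal P\varphi:=u\varphi_{xY}+u_x\varphi_Y+v\varphi_{YY}-u_Y\varphi_x+2au\varphi_Y-\varphi_{YYY}=f$$
has a solution with $\varphi=\varphi_Y=0$ at $Y=0$ and $\varphi-e(x)\in\mathcal E$ for some $e\in C_b^\infty(\mathbb R)$.

*Proof.* Let $\mathcal M=\mathcal M[w,w]$, with zeroth-order coefficient $H$. In the variables $(x,Y)$,
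$$\mathcal Mp=p_x+\frac vu\,p_Y-\Big(\frac{p_Y}u\Big)_Y+\Big(2a-\frac{u_{YY}}{u^2}\Big)p.$$
Substituting $p=u\varphi_Y-u_Y\varphi$ gives
$$\mathcal Mp=\mathcal P\varphi-\frac\varphi u\,(uu_{xY}+vu_{YY}+2auu_Y-u_{YYY})=\mathcal P\varphi,$$
by the $Y$-derivative of (1.3). So it suffices to solve $\mathcal Mp=f$ with $p/u^2\in\mathcal E$, and then to put $\varphi=u\int_0^Yp/u^2$.

In the variables $(x,z)$, solve $\mathcal Mp=f$ on $(-n,n)\times(1/n,n)$ with zero data on the parabolic boundary. The operator is admissible, and the right side of (2.2) is bounded below by a positive constant. Hence $|p|\le C\sqrt z$. For $z\ge1$ and small $\gamma$ we have $\mathcal M(\Theta e^{-\gamma z})\ge\frac\mu2e^{-\gamma z}$, so $|p|\le Ce^{-\gamma z}$. Let $n\to\infty$. Interior estimates give exponential decay of all derivatives for $z\ge1$. They also give (2.3) for $p$, with the exponent lowered by $\frac12$.

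Now repeat Steps 5 and 6. Since $zH$ is $C_b^\infty$ in $(x,t)$ for $t\le1$, Lemma 2.1(ii) gives $p=O(z^{1-})$. The functions $p_k=\partial_x^kp$ satisfy
$$\partial_xp_k-\sqrt w\,\partial_z^2p_k=\sum_{j\le k}H_{kj}p_j+f_k .$$
Here $H_{kj}$ and its $x$-derivatives are $O(1/z)$, while $f_k$ and its $x$-derivatives are bounded. The difference quotients thus obey the same inequality as in Step 5, and we get $p_k=O(z)$ for all $k$.

Finally, (2.6) holds for $\hat p=p/z$ with $g=\hat w^{-1/2}(t^2\hat p_x+zH\hat p-f)$. So $\hat p$ is $C_b^\infty$ in $(x,t)$. ∎

### 2.4 Existence and separation

**Lemma 2.4.** Suppose that $\mathcal V(\underline w)\le0$ and $c\,m(z)\le\underline w\le1-e^{-Cz}$ for $x<X$. Here $\underline w$ is $C^1$ and piecewise smooth, except that it may jump downwards at finitely many values of $x$. Then an attached layer exists on $(-\infty,X)$.

*Proof.* By (2.1), we can choose $\alpha\ge\sup a$ with $W_\alpha\ge\underline w$. Modify $\sqrt w$ outside $[c/n,1]$ so that (1.4) becomes uniformly parabolic. Solve it on $(-n,\min(n,X))\times(1/n,n)$ with data $W_\alpha$ on the parabolic boundary [Li].

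Classical comparison gives $\underline w\le w\le W_\alpha$, so the modification is inactive. Interior estimates allow us to let $n\to\infty$. ∎

We also need a subsolution for continuation. Let $w$ be an attached layer with $w\ge c_1m$ for $x\le X'$. Fix a smooth $\beta(z)$ with $0<\beta\le c_1m$ that equals $\frac{c_1}2(z+z^{4/3})$ near $0$ and is constant for large $z$. Put
$$\underline w=\big(1-K(x-X')\big)\beta(z),\qquad X'<x\le X'+\tfrac1{2K}.\tag{2.7}$$
Then
$$-\mathcal V(\underline w)\ge K\beta+\big(1-K(x-X')\big)^{3/2}\sqrt\beta\,\beta''-2\|a\|_\infty .$$
Since $\sqrt\beta\,\beta''\to+\infty$ as $z\to0$, the right side is nonnegative for some $K=K(c_1,\|a\|_\infty)$. Apply Lemma 2.4 to $w$ followed by (2.7). This extends the layer up to $X'+1/(2K)$.

*Proof of Proposition 1.1.* The function $W_\mu$ is a subsolution near $x=-\infty$, so an attached layer exists there. Proposition 2.2 gives uniqueness and smoothness, and hence a maximal layer.

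Suppose that $x_*<\infty$ and that $u_Y(x,0)\ge c>0$ for all $x<x_*$. The function $p=w_x$ satisfies
$$p_x-\sqrt w\,p_{zz}=\frac{p^2-2a(1+w)p}{2w}+2a'(1-w).$$
The right side is positive when $p\le-M$, where $M$ depends only on $\|a\|_{C^1}$. On $\{x\le X'\}$, with $X'<x_*$, we have $p\to0$ uniformly as $z\to0$, as $z\to\infty$, and as $x\to-\infty$. Considering a minimum point, we get $p\ge-M$.

Thus $u_{YY}=\frac12w_x-a(1-w)\ge-C$ for all $x<x_*$. Together with $u_Y\ge0$ and the bound on the wall shear, this gives $u\ge c'm(Y)$. Since $z\le Yu$, we obtain $w\ge c_1m(z)$ for all $x<x_*$. Using (2.7) with $X'$ close to $x_*$ extends the layer beyond $x_*$, a contradiction. ∎

## 3. Approximate solutions

In Sections 3 and 4 we assume that neither wall separates. Let $\chi$ be a cutoff with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$. We construct
$$\tilde\Psi^N=\sum_{k=0}^{N+1}\delta^kE_k+\sum_{k=0}^N\delta^{k+1}\Big[\chi(y)B_k\big(x,\tfrac y\delta\big)-\chi(1-y)\check B_k\big(x,\tfrac{1-y}\delta\big)\Big].$$
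Here $E_0=y$, each $E_k\in C_b^\infty(\bar S)$ is harmonic, and $B_k,\check B_k\in\mathcal E$. The reflection $\Psi\mapsto1-\Psi(x,1-y)$, $h\mapsto h(x,1-y)$ exchanges the walls. So we describe only the lower wall.

For $\Psi=\delta\psi(x,Y)$,
$$\delta\mathcal N(\Psi)=\big[\psi_Y(\partial_x+b_1)-\psi_x(\partial_Y+\delta b_2)-\delta^2(\partial_x+b_1)^2-(\partial_Y+\delta b_2)^2\big](\psi_{YY}+\delta^2\psi_{xx}),\tag{3.1}$$
with $b$ evaluated at $(x,\delta Y)$. Taylor expansion of the $E_k$ gives $\psi\sim\sum\delta^k\psi_k$, where
$$\psi_k=E_{k+1}(x,0)+P_k+B_k,\qquad P_k=\sum_{j=1}^{k+1}\frac{Y^j}{j!}\,\partial_y^jE_{k+1-j}(x,0).\tag{3.2}$$
We require $\psi_k=\partial_Y\psi_k=0$ at $Y=0$.

At order zero, (3.1) is the $Y$-derivative of (1.3). Take $\psi_0=\int_0^Yu_0$. Then (3.2) determines $B_0\in\mathcal E$ and $E_1(\cdot,0)\in C_b^\infty$. The upper wall determines $E_1(\cdot,1)$. Let $E_1$ be the bounded harmonic extension of these data.

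Suppose $E_0,\dots,E_k$ and $\psi_0,\dots,\psi_{k-1}$ are known. Then $P_k$ is known. Write $\psi_k=(1-e^{-Y})P_k+\varphi$. The coefficient of $\delta^k$ in (3.1) is $\partial_Y\mathcal P\varphi+f_k$, where $f_k$ is its value for $\varphi=0$.

We have $f_k\in\mathcal E$. Indeed, because the $E_j$ are harmonic, the polynomial parts of $\partial_Y^2\psi_j+\partial_x^2\psi_{j-2}$ cancel for all $j\le k$. All other factors grow at most polynomially in $Y$.

Solve $\mathcal P\varphi=\int_Y^\infty f_k$ by Lemma 2.3. Then $\psi_k$ satisfies both wall conditions and has the form (3.2). This defines $B_k$ and $E_{k+1}(\cdot,0)$. Do the same at the upper wall, and extend harmonically to get $E_{k+1}$.

The sum $\tilde\Psi^N$ equals $y$ on $\partial S$, and $\tilde\Psi^N_y=\delta^{N+1}\partial_yE_{N+1}$ there. Therefore
$$\Psi^N=\tilde\Psi^N-\delta^{N+1}\big[y(1-y)^2\,\partial_yE_{N+1}(x,0)-y^2(1-y)\,\partial_yE_{N+1}(x,1)\big]$$
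satisfies the boundary conditions exactly.

For $\tilde\Psi^N$, the last factor in (3.1) contains only the $B_k$, and the cutoff causes exponentially small errors. Taylor's formula then bounds (3.1) and its $(x,Y)$-derivatives by $C\delta^{N+1}$. Including the boundary correction, we get
$$\|\mathcal N(\Psi^N)\|_{C^k}\le C_{N,k}\,\delta^{N-1-k}.\tag{3.3}$$

Each family $\bar\Psi=\Psi^N$ has the following property.

> **(B)** $\bar\Psi\in C_b^\infty(\bar S)$ satisfies the boundary conditions in (1.2). On the half of $S$ next to the wall $y=i$,
> $$\big|\partial_x^j\partial_y^k\big(\bar\Psi_y-u_i(x,d/\delta)\big)\big|\le C\delta\,(1+\delta^{-k}e^{-\gamma d/\delta})\qquad(j+k\le5).$$

## 4. Linear stability without concavity

Let $\bar\Psi$ be any family satisfying (B). Put $(U,V)=\nabla^\perp\bar\Psi$ and $\omega=U_y-V_x$. The linearization of $\mathcal N$ at $\bar\Psi$ is
$$\begin{aligned}L\phi={}&U(\partial_x+b_1)\Delta\phi-\phi_x(\Delta U+b_2\omega)+\phi_y(\omega_x+b_1\omega)\\&+V(\partial_y+b_2)\Delta\phi-\delta^2(\Delta+2b\cdot\nabla+|b|^2)\Delta\phi .\end{aligned}\tag{4.1}$$

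Call $\phi$ *clamped* if $\phi=\phi_y=0$ on $\partial S$. A *$\sigma$-weight* is a smooth $\theta(x)>0$ with $|\theta^{(k)}|\le\sigma\theta$ for $k=1,2,3$. Put $\|g\|_\theta^2=\int_S\theta|g|^2$, and let $H^4_\theta$ be the corresponding Sobolev space.

**Theorem 4.1.** There are $\sigma,\delta_0,C>0$ with the following property. Let $\delta\le\delta_0$, let $\theta$ be a $\sigma$-weight, and let $\phi\in H^4_\theta$ be clamped with $L\phi=f_0+\operatorname{div}f$. Then
$$\|\nabla\phi\|_\theta+\delta\|\nabla^2\phi\|_\theta\le C(\|f_0\|_\theta+\|f\|_\theta).\tag{4.2}$$

### 4.1 The weighted energy inequality

Property (B), Proposition 2.2 and $V_y=-U_x$ give the following bounds, for small $\delta$ and $j+k\le4$:
$$\begin{gathered}c\,m(d/\delta)\le U\le C\,m(d/\delta),\qquad |\partial_x^jU|\le CU,\qquad|\partial_x^jV|\le C\delta,\\ d^{\,l}|\partial_x^j\partial_y^kU|\le C_l(\delta+\delta^{l-k})\qquad(j+k\ge1,\ l\ge0).\end{gathered}\tag{4.3}$$

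Let $\phi\in C_c^\infty(\bar S)$ be clamped. Then $G=\phi/U$ is smooth and vanishes on $\partial S$. Let $\rho(x)>0$ satisfy $|\rho^{(k)}|\le C_\rho\rho$ for $k\le3$. Put
$$\lambda=-\rho'/\rho,\qquad \Gamma=|\nabla G|+|G|/d,\qquad [G]^2=\int\rho\big(|\nabla G|^2+\delta^2U|\nabla^2G|^2\big).$$
Hardy's inequality and (4.3) give
$$|\nabla\phi|\le C\Gamma,\qquad \int\rho\big(\Gamma^2+\delta^2|\nabla^2\phi|^2\big)\le C[G]^2.\tag{4.4}$$

Define
$$D=UU_x+VU_y,\qquad Z=\tfrac12(\rho'''-b_1\rho''-2\rho'\partial_xb_1),$$
$$K_1=b_1U^2+\tfrac12D-\delta^2U_{yy},\qquad K_2=b_1U^2+\tfrac32D-2\delta^2U_{yy}.$$
For $\rho=1$, the next lemma is the computation in [GX, Section 6].

**Lemma 4.2.** With $C$ depending on $C_\rho$,
$$\begin{aligned}-\int\rho\,G\,L\phi\ \ge{}&\int\rho\Big[\delta^2U|\nabla^2G|^2+\big(K_1+\tfrac32\lambda U^2\big)G_x^2+\big(K_2+\tfrac12\lambda U^2\big)G_y^2\Big]\\&+\int Z\phi^2-C\delta[G]^2 .\end{aligned}$$

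*Proof.* Write $\approx$ for equality up to $O(\delta[G]^2)$. By (4.4), we may discard integrands of size
$$\delta\rho\Gamma^2,\qquad\delta^2\rho\Gamma|\nabla^2\phi|,\qquad\delta^2\rho\,\Gamma\, U|\nabla^2G|.$$
Let $I_1,\dots,I_5$ be the contributions of the five terms of (4.1), in order.

*First term.* Since $\Delta b_1=0$, integration by parts gives exactly
$$I_1=-\int\rho\phi(\partial_x+b_1)\Delta\phi=\int\rho\big[(b_1+\tfrac32\lambda)\phi_x^2+(b_1+\tfrac12\lambda)\phi_y^2\big]+\int Z\phi^2 .$$
Insert $\phi=UG$, and integrate the term containing $UU_y(G^2)_y$ by parts. Since $d|U_x|+d^2|U_y|\le C\delta$,
$$I_1\approx\int\rho\big[(b_1+\tfrac32\lambda)U^2G_x^2+(b_1+\tfrac12\lambda)(U^2G_y^2-UU_{yy}G^2)\big]+\int Z\phi^2 .$$

*Second term.* Put $M=\Delta U+b_2\omega$. Using $G\phi_x=\frac12U(G^2)_x+U_xG^2$, we get
$$I_2=\tfrac12\int\rho G^2(U_xM-UM_x+\lambda UM).$$
Both $M-U_{yy}$ and its $x$-derivative are $O(\delta/d^2)$. Hence
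$$I_2\approx\tfrac12\int\rho G^2(U_xU_{yy}-UU_{xyy}+\lambda UU_{yy}).$$

*Third term.* We have $\omega_x+b_1\omega=U_{xy}+b_1U_y+O(\delta)$ and $G\phi_y=\frac12U(G^2)_y+U_yG^2$. Hence
$$I_3\approx\tfrac12\int\rho G^2\big(UU_{xyy}-U_yU_{xy}+b_1(UU_{yy}-U_y^2)\big).$$

*Fourth term.* We have $|\nabla(VG)|+|\nabla(V_xG)|\le C\delta\Gamma$. So the part containing $b_2$ is negligible after one integration by parts, and so is $\int(\rho V)_xG\phi_{xy}$. Since $\phi_{xy}=UG_{xy}+U_yG_x+O(\Gamma)$,
$$-\int\rho VG\phi_{xxy}\approx\int\rho VG_x(UG_{xy}+U_yG_x)=\tfrac12\int\rho DG_x^2 .$$
The remaining part of $I_4$ is exactly
$$\begin{aligned}-\int\rho VG\phi_{yyy}&=\int\rho\,(VG_y+V_yG)(UG_{yy}+2U_yG_y+U_{yy}G)\\&=\int\rho\big[\tfrac32DG_y^2-\tfrac12(UU_{xyy}+VU_{yyy})G^2\big].\end{aligned}$$

*Fifth term.* The parts containing $b$ are negligible after one integration by parts. Since $|U_x|+|U_{xx}|\le CU$,
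$$\delta^2\int\rho G\phi_{xxxx}\approx\delta^2\int\rho G_{xx}\phi_{xx}\approx\delta^2\int\rho UG_{xx}^2 .$$
Similarly,
$$2\delta^2\int\rho G\phi_{xxyy}\approx2\delta^2\int\rho G_{xy}(UG_{xy}+U_yG_x+U_{xy}G)\approx\delta^2\int\rho\,(2UG_{xy}^2-U_{yy}G_x^2).$$
Here the term with $U_{xy}G$ was integrated by parts in $x$, using $\delta^2(|U_{xy}|+|U_{xxy}|)\le C\delta$. Finally,
$$\int_0^1G\phi_{yyyy}\,dy=\int_0^1\big(UG_{yy}^2-2U_{yy}G_y^2+\tfrac12U_{yyyy}G^2\big)dy-\big[U_yG_y^2\big]_{y=0}^{y=1}.$$
The boundary contribution is nonnegative, because $U_y>0$ at $y=0$ and $U_y<0$ at $y=1$.

*Sum.* The derivative terms add up to those in the statement. The two terms in $\lambda UU_{yy}G^2$ cancel. The remaining coefficient of $\rho G^2$ is $-\frac12\mathcal R$, where
$$\mathcal R=UU_{xyy}+VU_{yyy}+U_yU_{xy}-U_xU_{yy}+b_1(UU_{yy}+U_y^2)-\delta^2U_{yyyy}.$$
For $y\le\frac12$, let $(u,v)$ be the lower layer. Then $|V-\delta v|\le C\delta d$ and $|b_1-2a_0|\le Cd$. With (B), this gives
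$$d^2\mathcal R=Y^2\partial_Y^2\big(uu_x+vu_Y+a_0u^2-u_{YY}\big)+O(\delta)=O(\delta),$$
by (1.3). The upper half is the same. So $\int\rho\mathcal RG^2\approx0$. ∎

### 4.2 A Gårding inequality

We need a Hardy-type inequality from [GI1, GZ1]. For every $\epsilon>0$,
$$\int_0^1g^2\,dy\le\epsilon\,\delta^2\int_0^1Ug_y^2\,dy+C_\epsilon\int_0^1U^2g^2\,dy.\tag{4.5}$$
To prove it, fix $s<1$. Take a cutoff $\zeta$ that equals $1$ for $y\le s\delta/2$ and vanishes for $y\ge s\delta$. Then $\int(\zeta g)^2\le4\int y^2|(\zeta g)_y|^2$. We have $y^2\le Cs\delta^2U$ on the support of $\zeta$, and $U\ge cs$ where $d\ge s\delta/2$. Treat the upper wall in the same way, and take $s$ small.

**Lemma 4.3.** There are $\sigma<\min(1,\mu)$, $R$ and $C$ with the following property. Let $\delta$ be small, $\theta$ a $\sigma$-weight, and $t\ge0$. If $\phi\in H^4_\theta$ is clamped and $(L-t)\phi=f_0+\operatorname{div}f$, then
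$$\|\nabla\phi\|_\theta+\delta\|\nabla^2\phi\|_\theta\le C\big(\|f_0\|_\theta+\|f\|_\theta+\|1_{\{|x|\le R+1\}}\phi\|_\theta\big).\tag{4.6}$$

*Proof.* By density we may assume $\phi\in C_c^\infty(\bar S)$. The functions $K_1,K_2$ are bounded uniformly in $\delta$. By (B) and Proposition 2.2, as $x\to\pm\infty$,
$$K_1=\alpha_\pm(1+\bar u_{\alpha_\pm}^2)+o(1)+O(\delta),\qquad K_2=2\alpha_\pm+o(1)+O(\delta).$$
Fix $R$ so that $K_1,K_2\ge\mu$ for $|x|\ge R$ and all small $\delta$.

Let $\lambda_0\ge0$ be smooth, supported in $\{|x|\le R+1\}$, and equal to a constant $\Lambda$ on $[-R,R]$. Take
$$\rho=\theta\,\exp\Big(-\int_{-\infty}^x\lambda_0\Big).$$
Then $\rho$ is comparable to $\theta$, and $\lambda\ge\lambda_0-\sigma$. We bound the first integral in Lemma 4.2 from below, for each fixed $x$.

- For $|x|\ge R$ and small $\sigma$, the coefficients of $G_x^2$ and $G_y^2$ are at least $\mu/2$.
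- For $|x|\le R$, apply (4.5) to $G_x$ and $G_y$. With $C_0=\sup(|K_1|+|K_2|)$, this gives
$$(C_0+\mu)\int|\nabla G|^2dy\le\tfrac12\delta^2\int U|\nabla^2G|^2dy+C_1\int U^2|\nabla G|^2dy .$$
Choose $\Lambda=2C_1+1$.

The first integral is then at least $\frac12\min(1,\mu)[G]^2$.

For $|x|\ge R+1$ we have $|Z|\le C\sigma\rho$, with $C$ independent of $\Lambda$. For small $\sigma$, this part of $\int Z\phi^2$ is absorbed by Poincaré's inequality. For $|x|\le R+1$ we use only $|Z|\le C\theta$. With $\Lambda$ and $\sigma$ fixed, take $\delta$ small. Since $t\rho G\phi\ge0$, we obtain
$$c[G]^2\le-\int\rho\,G\,(L-t)\phi+C\int_{|x|\le R+1}\theta\phi^2 .$$
The first term on the right is at most $C(\|f_0\|_\theta+\|f\|_\theta)[G]$. Now use (4.4). ∎

### 4.3 Proof of Theorem 4.1

Suppose the theorem fails for the $\sigma$ of Lemma 4.3. Then there are $\delta_n\to0$, $\sigma$-weights $\theta_n$, and clamped $\phi_n$ for which the left side of (4.2) equals $1$, while the norms of the forcing tend to $0$. Normalize $\theta_n(0)=1$, so that $e^{-\sigma|x|}\le\theta_n\le e^{\sigma|x|}$.

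By (4.6), $\|\phi_n\|_{L^2(|x|\le R+1)}\ge c$. On bounded parts of $S$, a subsequence converges weakly in $H^1$ and strongly in $L^2$. The limit $\phi$ satisfies
$$\phi\ne0,\qquad\phi|_{\partial S}=0,\qquad\int e^{-\sigma|x|}|\nabla\phi|^2\le1 .$$

By (4.3), $(U,V)\to(1,0)$ in $C^3$ on compact subsets of the open strip. So $(\partial_x+b_1)\Delta\phi=0$ in distributions. Equivalently,
$$\partial_x(e^{2h}\Delta\phi)=0 .$$
For $\zeta\in C_c^\infty(S)$, the number $\langle e^{2h}\Delta\phi,\zeta(\cdot+s,\cdot)\rangle$ is therefore independent of $s$. By (1.1), $e^{2h}\le Ce^{-2\mu|x|}$ for $x\le0$. So this number is $O(e^{(\sigma/2-2\mu)s})$ as $s\to+\infty$, and it must vanish.

Thus $\Delta\phi=0$. The coefficients $\int_0^1\phi\sin(k\pi y)\,dy$ are then linear combinations of $e^{k\pi x}$ and $e^{-k\pi x}$. The growth bound forces them to vanish. Hence $\phi=0$, a contradiction. ∎

### 4.4 Solvability

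Define the uniformly local norms $\|g\|_k=\sup_{s}\|g\|_{H^k((s,s+1)\times(0,1))}$. For a small fixed $\sigma'$, the functions $\theta_s=\operatorname{sech}(\sigma'(x-s))$ are $\sigma$-weights.

**Corollary 4.4.** Let $\delta$ be small and $\|f\|_0<\infty$. Then $L\phi=f$ has exactly one clamped solution with $\|\phi\|_4<\infty$, and
$$\|\phi\|_4\le C\delta^{-6}\|f\|_0 .$$

*Proof.* Theorem 4.1 with the weights $\theta_s$ gives $\|\phi\|_1\le C\|f\|_0$. The local elliptic estimate for the clamped bilaplacian, together with (4.3), gives
$$\|\phi\|_4\le C\delta^{-2}\big(\|f\|_0+\|\phi\|_3+\delta^{-2}\|\phi\|_1\big).$$
Since $\|\phi\|_3\le C\|\phi\|_4^{2/3}\|\phi\|_1^{1/3}$, the bound and uniqueness follow.

For existence, fix $\delta$ and consider $L-t:H^4\cap H^2_0(S)\to L^2(S)$ for $t\ge0$. Lemma 4.3 with $\theta=1$, and elliptic regularity, give
$$\|\phi\|_{H^4}\le C_{\delta,t}\big(\|(L-t)\phi\|_{L^2}+\|\phi\|_{L^2(|x|\le R+1)}\big).$$
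The last term is compact. So $L-t$ has closed range and finite-dimensional kernel. The index of a continuous family of such semi-Fredholm operators is constant [Ka, IV.5].

For large $t$, the form of $t-L$ is coercive on $H^2_0$, so $L-t$ is invertible. Hence $L$ has index zero. It is injective by Theorem 4.1, and therefore onto.

For general $f$, solve with right side $f1_{\{|x|\le n\}}$ and pass to a weak local limit. ∎

## 5. Proof of Theorem A

### Existence and the leading-order estimate

Assume (a), and linearize at $\Psi^N$. Then
$$\mathcal N(\Psi^N+\phi)=\mathcal N(\Psi^N)+L\phi+\mathcal B(\phi,\phi),\qquad\mathcal B(f,g)=\nabla^\perp f\cdot(\nabla+b)\Delta g,$$
and $\|\mathcal B(f,g)\|_0\le C\|f\|_4\|g\|_4$. Let $N\ge14$ and let $\delta$ be small. By (3.3) and Corollary 4.4, the map
$$\phi\mapsto-L^{-1}\big(\mathcal N(\Psi^N)+\mathcal B(\phi,\phi)\big)$$
is a contraction on a ball $\|\phi\|_4\le C_N\delta^{N-7}$ of clamped functions. Call its fixed point $\phi^N$.

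For $k\ge1$, elliptic regularity gives
$$\|\phi^N\|_{k+4}\le C\delta^{-2}\big(\delta^{N-1-k}+\delta^{-k-2}\|\phi^N\|_{k+3}+\|\phi^N\|_{k+3}^2\big).$$
Hence $\phi^N\in C_b^\infty$. By induction, there are numbers $n_k$, independent of $N$, such that
$$\|\phi^N\|_{C^k}=O(\delta^{N-n_k})\qquad\text{for }N\ge n_k.\tag{5.1}$$

Fix $N_0\ge\max(14,n_6+1)$, and put $\Psi=\Psi^{N_0}+\phi^{N_0}$. This solves (1.2) and satisfies (B). Now (B) and (4.3) give (1.5) and the first estimate in assertion 1. In particular, (a) implies (b).

From now on, $L$ denotes the linearization at $\Psi$. Theorem 4.1 applies to it.

### Uniqueness and the full expansion

If $\Psi+\phi$ is another solution, then
$$L\phi=-\operatorname{div}(\Delta\phi\,\nabla^\perp\phi)-\Delta\phi\;b\cdot\nabla^\perp\phi .$$
Theorem 4.1 gives
$$\delta\|\nabla^2\phi\|_{\theta_0}\le C\|\nabla\phi\|_\infty\|\nabla^2\phi\|_{\theta_0}.$$
So $\phi=0$ if $\|\nabla\phi\|_\infty\le\delta/(2C)$. This is assertion 2.

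It follows that $\Psi=\Psi^M+\phi^M$ for each $M\ge N_0$, once $\delta$ is small enough. For $M\ge N$ we have $\|\Psi^M-\Psi^N\|_{C^k}=O(\delta^{N+1-k})$. Taking $M$ large in (5.1) completes assertion 1.

### The ends

Fix $\delta$. Differentiating (1.2) in $x$ gives $|L\Psi_x|\le C_\delta|\partial_xb|$. The right side tends to $0$ as $|x|\to\infty$. The function $\Psi_x$ is clamped, so Theorem 4.1 gives $\|\nabla\Psi_x\|_{\theta_s}\to0$ as $s\to\pm\infty$.

Every limit of translates of $\Psi$ is therefore independent of $x$. Its velocity $U_1(y)$ is positive in $(0,1)$. With $\alpha=\alpha_\pm$, it solves the Jeffery–Hamel problem
$$\alpha U_1^2-\delta^2(U_1''+4\alpha^2U_1)=k_1,\qquad U_1(0)=U_1(1)=0,\qquad\int_0^1U_1=1,$$
for a constant $k_1$. By (B), $k_1=-\delta^2U_1''(0)=\alpha+O(\delta)>0$.

Let $U_2\ge0$ be any solution of this problem, with constant $k_2$. We argue as in [GX, Appendix C]. Put
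$$\mathcal H=-\delta^2\partial_y^2+\alpha(U_1+U_2)-4\alpha^2\delta^2 .$$
Then $\mathcal HU_1=k_1+\alpha U_1U_2>0$. Pairing with the first Dirichlet eigenfunction shows that $\mathcal H$ is positive definite.

Also $\mathcal H(U_1-U_2)=k_1-k_2$ and $\int(U_1-U_2)=0$. Pairing with $U_1-U_2$ gives $U_1=U_2$. So the limit is unique, which proves assertion 3.

### (b) implies (a)

We treat the lower wall. Put $u^\delta=U(x,\delta Y)$ and $v^\delta=\delta^{-1}V(x,\delta Y)$. By (1.5), the $u^\delta$ are uniformly Lipschitz and $|v^\delta|\le CY$. Along a subsequence, $u^\delta\to u$ locally uniformly, and $v^\delta\to v=-\int_0^Yu_x$ weak-* in $L^\infty_{\rm loc}$. The limit satisfies
$$c\,m(Y)\le u\le C\,m(Y),\qquad|u-1|\le Ce^{-\gamma Y}.$$

With $\omega=\Delta\Psi$, the nonlinear term in (1.2) is $(\partial_x+b_1)(U\omega)+(\partial_y+b_2)(V\omega)$, where
$$U\omega=\tfrac12(U^2-V^2)_y-(UV)_x,\qquad V\omega=(UV)_y+\tfrac12(U^2-V^2)_x .$$
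In this form we may pass to the limit in $\delta\mathcal N(\Psi)=0$. The result is $\partial_Y\mathcal K=0$ in distributions, where
$$\mathcal K=(u^2-u)_x+\big((u-1)v\big)_Y+a_0(u^2-1)-u_{YY}.$$
The translates of $\mathcal K$ to $Y=\infty$ tend to zero, because $u-1$ decays exponentially. So $\mathcal K=0$. This is (1.3), and it shows that $u_{YY}\in L^\infty_{\rm loc}$.

The von Mises change of variables is locally bi-Lipschitz for $Y>0$. Hence $w=u^2$ is locally Lipschitz, has $w_{zz}\in L^\infty_{\rm loc}$, and solves (1.4) almost everywhere. By interior regularity it is smooth. It is comparable to $m(z)$, so it is an attached layer on $\mathbb R$. ∎

## 6. Geometry and proof of Theorem B

**Lemma 6.1.** Let $\Omega$ be a plane domain bounded by two smooth simple curves that run from $0$ to $\infty$ and are otherwise disjoint. Suppose that, for small and for large $r$, it is given in polar coordinates by $g_0(r)<\vartheta<g_1(r)$. Suppose also that, as $r\to0$ and as $r\to\infty$, the width $g_1-g_0$ has a positive limit and $(r\partial_r)^kg_i\to0$ for all $k\ge1$. Then $\Omega$ is a nozzle.

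*Proof.* The domain $\Sigma=-\log\Omega$ is a smooth strip. Its translates towards the two ends converge smoothly to straight strips, whose widths we call $\alpha_\pm$. Let $\Phi:\Sigma\to S$ be a conformal map that preserves the ends. Then $\operatorname{Im}\Phi$ is bounded and harmonic, with boundary values $0$ and $1$.

By Schauder estimates, the translates of $\operatorname{Im}\Phi$ converge smoothly to the unique bounded solution on the straight strip, which is linear. Thus $\Phi'\to1/\alpha_\pm$, and its derivatives tend to $0$. By Hopf's lemma, $\Phi'\ne0$ on the boundary.

For $F=\exp(-\Phi^{-1})$ we have
$$h_x-ih_y=-F''/F'=(\Phi^{-1})'-(\Phi^{-1})''/(\Phi^{-1})',$$
and (1.1) follows. ∎

The domains of [GX] satisfy these hypotheses and have $a_i>0$, by Lemmas 2.1 and 2.3 of that paper. So Theorems A and B(1) contain their theorem.

**Lemma 6.2.** Every wall function $a$ with $\|a\|_\infty<\pi$ is the wall function of both walls of some nozzle.

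*Proof.* Let $p$ be the bounded harmonic function in $S$ that equals $a$ on both walls. It is even about $y=\frac12$, so $g=p+i\int_{1/2}^yp_x\,dy'$ is holomorphic. Also $g\in C_b^\infty(\bar S)$, and $g\to\alpha_\pm$ at the ends.

Define $F$ by $F'=\exp\big(-\int_{i/2}^{x+iy}g\big)$. Then $h_x-ih_y=g$, so (1.1) holds. Moreover,
$$|\arg F'|=\Big|\int_{1/2}^yp\,dy'\Big|<\pi/2 .$$
So $\operatorname{Re}F'>0$ on the convex set $S$, and $F$ is injective. ∎

*Proof of Theorem B(1).* The function $I$ lies between two positive constants and satisfies $I'=1-4T$. Put $\ell=\sqrt{8I/3}$ and $\underline w=f(\zeta)$, where $\zeta=z/\ell(x)$ and
$$f(\zeta)=\frac\zeta{30}+\frac25\,\zeta^{4/3}\quad(\zeta\le1),\qquad f(\zeta)=1-\frac{17}{30\,\zeta}\quad(\zeta\ge1).$$
The function $f$ is $C^1$, with $f(1)=13/30$ and $f'(1)=17/30$. So $\underline w$ has the regularity and bounds required in Lemma 2.4. Direct computation gives
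$$-\ell^2\,\mathcal V(\underline w)=\sqrt f\,f''+\tfrac43\zeta f'+\tfrac{16}3\,T\,(1-f-\zeta f').$$

For $\zeta<1$ we have $0\le1-f-\zeta f'\le1$, so the last term is at least $-\frac19$. On the other hand, $\sqrt f\,f''\ge\frac49(\frac25)^{3/2}>\frac19$.

For $\zeta>1$ the last term vanishes, and the other two add up to
$$\frac{17}{15\,\zeta^3}\Big(\tfrac23\zeta^2-\sqrt f\Big).$$
This is nonnegative, because $f\le\frac49\big(1+4(\zeta-1)\big)\le\frac49\zeta^4$.

So $\underline w$ is a subsolution on the whole line, and Lemma 2.4 applies.

*Proof of Theorem B(2).* Given $X>1$, choose a wall function with $|a|\le1$ such that:

- $a=1$ for $x\le-1$ and for large $x$;
- $a\ge0$ on $[-1,0]$;
- $a\ge-\frac1{96(x+2)}$ for $x\ge0$, with equality on $[1,X]$.

Then $I(0)\le\frac54$, and $I'\le1+\frac{I}{24(x+2)}$ for $x\ge0$. Hence $I\le2(x+2)$ for $x\geq0$, and $T\ge-1/48$ everywhere. By part 1, the nozzle given by Lemma 6.2 satisfies (a).

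Along $[1,X]$ the wall speed decreases by the factor $((X+2)/3)^{1/96}$. On that interval $u_{YY}(x,0)=-a(x)>0$. Since $u$ is bounded and nondecreasing in $Y$, it has an inflection point.

*Proof of Theorem B(3).* Take a wall function with $a\le1$ everywhere and $a=-6$ on $[0,1]$. Suppose $x_*>1$. By Step 1 of Proposition 2.2 and (2.1), the function $r=1-w$ satisfies $e^{-3z}\le r\le1$.

On $[0,1]\times[0,\pi]$ we have $r_x=\sqrt w\,r_{zz}+12r$. Comparison gives $r\ge e^{11x-3\pi}\sin z$. At $(1,\pi/2)$ this contradicts $r\le1$. So the wall separates.

The substitution $a\mapsto\epsilon a(\epsilon x)$, $w\mapsto w(\epsilon x,\sqrt\epsilon z)$ preserves (1.4), and hence preserves separation. Apply Lemma 6.2 with $\epsilon$ small.

*Proof of Theorem B(4).* Put $\alpha=\|a\|_\infty$, and let $K$ be the constant in (2.7) for $X'=X$. Choose a wall function $\tilde a$ with $|\tilde a|\le\alpha$, equal to $a$ for $x\le X$ and to $\alpha$ for $x\ge X+1/(2K)$.

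Define $\underline w$ to be $w$ for $x\le X$, the function (2.7) on the next interval, and $\epsilon W_\alpha$ afterwards. For small $\epsilon$, this is a subsolution for $\tilde a$ whose jumps are downward. By Lemma 2.4, $x_*(\tilde a)=\infty$. By uniqueness, the layer of $\tilde a$ equals $w$ for $x\le X$. Lemma 6.2 provides the nozzle. ∎
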